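\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\title[A Castelnuovo--de Franchis inequality]{A Castelnuovo--de Franchis inequality in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14G17; Secondary 14F20, 14K12, 14J29}
\keywords{irrational pencil, Betti number, supersingular abelian variety, Hodge index theorem.}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}

\newtheorem{thm}{Theorem}[section]
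\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem*{nott}{Notation and terminology}

\begin{document}

\begin{abstract}
We prove that, for smooth projective varieties in characteristic $p$ with no pencil of genus greater than half the irregularity, $b_2$ grows superlinearly in $b_1$. If the Albanese variety is supersingular, the asymptotically sharp lower bound is $b_1^{3/2}$.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to bound the second Betti number of an irregular variety in positive characteristic from below in terms of the first. Let $X$ be a smooth projective variety. Its \emph{irregularity} is $q(X):=\dim\Alb X=b_1(X)/2$. A \emph{pencil of genus $g$} on $X$ is a morphism $f\colon X\to C$ onto a smooth curve of genus $g$ with $f_*\mathcal O_X=\mathcal O_C$. A variety with such a pencil can have large $b_1$ and small $b_2$. The problem is to decide how fast $b_2$ must grow when no pencil accounts for most of $b_1$.

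Over $\C$, the problem goes back to Castelnuovo and de Franchis: a surface with no pencil of genus at least two satisfies $p_g\geq 2q-3$, see \cite[IV.5]{BHPV}. Further linear inequalities were found by Causin and Pirola \cite{CP}, who studied the cup product by means of Hermitian matrices, and by Lazarsfeld and Popa \cite{LP}. These arguments use holomorphic forms and Hodge theory.

Much less is known in characteristic $p$, where global $1$-forms do not compute $b_1$. Shepherd-Barron \cite{SB} showed that a minimal surface of general type with $c_2<0$ has a curve as its Albanese image. Thus $b_2\geq 2b_1-2$ holds for the other minimal surfaces of general type. We know of no earlier superlinear bound in positive characteristic.

We work with a morphism $a\colon X\to A$ to an abelian variety which is \emph{generating}, that is, whose image lies in no translate of a proper abelian subvariety. We say that $a$ is \emph{curve-dominated} if there is a quotient $A\to B$ with $\dim B>(\dim A)/2$ such that the image of $X$ in $B$ is a curve.

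\begin{thm}\label{mainthm}
There is an absolute constant $c>0$ with the following property. Let $X$ be a smooth projective variety over an algebraically closed field of characteristic $p>0$, and let $a\colon X\to A$ be generating and not curve-dominated. Let $q:=\dim A\geq 1$, let $s$ be the number of distinct slopes of the Newton polygon of $A$, and let $r$ be the rank of $a^*\colon H^2(A,\Q_\ell)\to H^2(X,\Q_\ell)$.
\begin{enumerate}
\item\label{main1} We always have
\[
r\geq c\,q\cdot\max\bigl\{\exp\bigl(c\sqrt{\log q}\bigr),\ q^{c/\log (2s)}\bigr\}.
\]
\item\label{main2} If $s\leq 2$, for example if $A$ is ordinary, then $r\geq q^{3/2}/68$.
\item\label{main3} If $s=1$, that is, if $A$ is supersingular, then $r>(\sqrt{2q}-1)^3$.
\end{enumerate}
\end{thm}

Together with the examples in Section \ref{ex_section}, this gives the following.

\begin{corollary}\label{maincor}
Fix an algebraically closed field $\Bbbk$ of characteristic $p>0$, and consider smooth projective varieties $X$ over $\Bbbk$.
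\begin{enumerate}
\item\label{cor1} If $q=q(X)\geq 1$ and $X$ has no pencil of genus greater than $q/2$, then $b_2(X)\geq c\,q\exp(c\sqrt{\log q})$.
\item\label{cor2} Among the varieties in \eqref{cor1} with $\Alb X$ supersingular,
\[
\liminf_{b_1(X)\to\infty}\frac{b_2(X)}{b_1(X)^{3/2}}=1.
\]
\item\label{cor3} Let $E$ be a supersingular elliptic curve and let $n$ be the rank of $E(\Bbbk(X))/E(\Bbbk)$. Assume that $E(\Bbbk(C))/E(\Bbbk)$ has rank at most $n/2$ for every pencil $X\to C$. Then
\[
n<2\bigl(\rho(X)^{1/3}+1\bigr)^2,
\]
where $\rho(X)$ is the Picard number. This bound is asymptotically attained.
\end{enumerate}
\end{corollary}

In particular, no exponent greater than $3/2$ is possible in general, in any characteristic $p$. We do not prove that the exponent $3/2$ holds when $s\geq 3$; see Remark \ref{openrmk}.

The proof proceeds as follows. We specialize to a finite field. There, by Tate's theorem \cite{T1}, every Frobenius eigenvector in $H^1(A)$ gives a nef real divisor class of square zero on $X$ (Section \ref{fin_section}). The Hodge index theorem then bounds the rank of the cup product on each pair of eigenspaces (Section \ref{null_section}). This is enough if some eigenvalue has large multiplicity. Otherwise we must show that the eigenvalues have many distinct products. For this we combine their slopes with sumset estimates of Woodall, Hajela and Seymour \cite{W,HS} and of Gowers, Green, Manners and Tao \cite{GGMT}.

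\begin{nott}
Varieties are irreducible. We fix a prime $\ell\neq p$ and an isomorphism $\overline{\Q}_\ell\simeq\C$, and we trivialize Tate twists. We write $H^i(X)$ for $H^i_{\text{\'et}}(X,\overline{\Q}_\ell)$, regarded as a complex vector space. For a self-adjoint operator $T$, we write $T=T_+-T_-$ for the decomposition into positive and negative parts, and $\|T\|_k:=(\tr|T|^k)^{1/k}$. All constants implied by $O(\cdot)$ are absolute.
\end{nott}

\section{Null forms}\label{null_section}

This section contains the linear algebra. Let $N$ be a real vector space with a symmetric form of signature $(1,\dim N-1)$, extended bilinearly to $N_\C$. Fix a component of $\{x^2>0\}$, and let $\sC$ be its boundary with $0$ removed. For $\xi$, $\eta\in\sC$ we have $\xi\cdot\eta\geq 0$, with equality if and only if $\xi$ and $\eta$ are proportional.

\begin{definition}
Let $W$ be a complex vector space of finite dimension $m\geq 1$.
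\begin{enumerate}
\item A \emph{null form} on $W$ is a sesquilinear map $[\ ,\ ]\colon W\times W\to N_\C$ such that $[v,v]\in\sC$ for all $v\neq 0$.
\item For $\xi\in\sC$, let $W_\xi$ be the radical of the positive semidefinite Hermitian form $[v,w]\cdot\xi$. Thus $W_\xi=\{v\mid [v,v]\in\R\xi\}$. We call $W$ \emph{stable} if $\dim W_\xi<m/2$ for all $\xi\in\sC$.
\item If $W$ and $W'$ carry null forms, let $r(W,W')$ be the rank of the Hermitian form
\[
(v\otimes v',w\otimes w')\longmapsto[v,w]\cdot[v',w']
\]
on $W\otimes W'$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{easylem}
For every $\xi\in\sC$, we have
\[
r(W,W')\geq\dim W_\xi\cdot(\dim W'-\dim W'_\xi).
\]
\end{lemma}

\begin{proof}
On $W_\xi$, the null form is $\xi$ times a positive definite form. So the Hermitian form on $W_\xi\otimes W'$ is the tensor product of this definite form with $[v',w']\cdot\xi$.
\end{proof}

Let $h$ be a vector in the chosen component with $h^2=1$. Choose a basis $\{n_i\}$ of $h^\perp$ with $n_i\cdot n_j=-\delta_{ij}$. Then $\langle v,w\rangle:=[v,w]\cdot h$ is an inner product on $W$, and
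\begin{equation}\label{Teq}
[v,w]=\langle v,w\rangle h+\sum_i\langle T_iv,w\rangle n_i
\end{equation}
for self-adjoint operators $T_i$. The next lemma is a normalization in the style of Kempf and Ness \cite{KN}.

\begin{lemma}\label{ballem}
If $W$ is stable, then we can choose $h$ so that $\tr T_i=0$ for all $i$.
\end{lemma}

\begin{proof}
Fix one such vector $h_0$. Let $F(h)$ be the determinant of $[\ ,\ ]\cdot h$ relative to $[\ ,\ ]\cdot h_0$. Every $h$ can be written as $xh_0+y\xi$, where $\xi\in\sC$, $\xi\cdot h_0=1$, $0<x\leq 1$, $y\geq 0$ and $x^2+2xy=1$.

Set $j:=\lceil m/2\rceil-1$. The vectors $\xi$ above form a compact set. By stability, there is $\delta>0$ such that each form $[\ ,\ ]\cdot\xi$ has at least $m-j$ eigenvalues $\geq\delta$. Hence $F(h)\geq x^j(\delta y)^{m-j}$. As $y\to\infty$ we have $xy\to 1/2$, and so $F(h)\to\infty$ because $m-j>j$. Therefore $F$ has a minimum. At the minimum, the derivative of $\log F$ in the direction $n_i$ vanishes, and this derivative is $-\tr T_i$.
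\end{proof}

For any choice of $h$, consider the positive semidefinite matrix
\[
G:=(\tr T_iT_j)_{i,j}.
\]
The exponent $3/2$ comes from the following lemma. Its proof is an operator version of the familiar fact that the cubes of the eigenvalues of a graph have nonnegative sum.

\begin{lemma}\label{cubelem}
Let $\lambda_1,\dots,\lambda_d$ be the nonzero eigenvalues of $G$.
\begin{enumerate}
\item\label{cube1} $\sum_j\lambda_j=m^2+m-\sum_i(\tr T_i)^2\leq 2m^2$.
\item\label{cube2} $\sum_j\max\{\lambda_j-1,0\}^3\leq m(m+1)(m+3)$.
\item\label{cube3} $\|G\|_3\leq 4m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give $\End W$ the Hilbert--Schmidt inner product, and define self-adjoint operators on it by
\[
P(u):=(\tr u)\,\mathrm{id}_W,\quad
\Lambda(u):=\sum_i(\tr T_iu)\,T_i,\quad
\Psi(u):=\sum_iT_iuT_i.
\]
The only nonzero eigenvalue of $P$ is $m$, with multiplicity one. The nonzero eigenvalues of $\Lambda$ are the $\lambda_j$.

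Polarizing the identity $[v,v]^2=0$ gives
\[
[v,w]\cdot[v',w']+[v',w]\cdot[v,w']=0.
\]
Substitute \eqref{Teq}. For $u=\langle\,\cdot\,,w'\rangle v'$, the result is
\[
\bigl\langle(P(u)-\Lambda(u)+u-\Psi(u))v,\,w\bigr\rangle=0.
\]
Such operators $u$ span $\End W$, so
\[
\Psi=1+P-\Lambda.
\]
The operator $u\mapsto xuy$ has trace $\tr x\cdot\tr y$. Taking traces gives \eqref{cube1}. The same formula gives
\[
\tr\Psi^3=\sum_{i,j,k}|\tr T_iT_jT_k|^2\geq 0.
\]
Since $\Psi\leq 1+P$, the min-max principle now shows that
\[
\tr\Psi_-^3\leq\tr\Psi_+^3\leq\tr(1+P)^3=m(m+1)(m+3)\leq 8m^3.
\]
As $0\leq\Lambda\leq 1+P+\Psi_-$, we get $\|\Lambda\|_3\leq 2m+2m$, which is \eqref{cube3}.

We assert and use \eqref{cube2} only when $\tr T_i=0$ for all $i$. In that case $P$ and $\Lambda$ have orthogonal images. So the numbers $1-\lambda_j$ are eigenvalues of $\Psi$, and \eqref{cube2} is the above bound for $\tr\Psi_-^3$.
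\end{proof}

\begin{proposition}\label{nullprop}
Let $W$ be stable of dimension $m$.
\begin{enumerate}
\item\label{null1} For every $W'$ of dimension $m'$ with a null form, we have $r(W,W')\geq m'\sqrt m/13$.
\item\label{null2} The vectors $[v,w]$ span a subspace of $N_\C$ of dimension greater than $(\sqrt m-1)^3$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $h$ as in Lemma \ref{ballem}.

\eqref{null1}
Define $T'_i$ and $G'$ for $W'$ using the same $h$ and $n_i$. Then $r(W,W')$ is the rank of $R:=1-\sum_iT_i\otimes T'_i$. Since $\tr T_i=0$, we have
\[
\tr R=mm',\qquad \tr R^2=mm'+\tr GG'.
\]
By H\"older's inequality and Lemma \ref{cubelem} \eqref{cube1}, \eqref{cube3},
\[
\tr GG'\leq\|G\|_{3/2}\|G'\|_3\leq\|G\|_1^{1/2}\|G\|_3^{1/2}\|G'\|_3\leq 4\sqrt8\,m^{3/2}m'.
\]
Thus $\tr R^2\leq 13m^{3/2}m'$. The rank of $R$ is at least $(\tr R)^2/\tr R^2$, and the assertion follows.

\eqref{null2}
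By \eqref{Teq}, the dimension in question is that of the span of $\mathrm{id}_W$ and the $T_i$. This is $1+d$, where $d$ is the rank of $G$. We may assume that $m\geq 2$ and $d\leq m^{3/2}$. Note that $m(m+1)(m+3)\leq(m+4/3)^3$. Lemma \ref{cubelem} \eqref{cube1}, \eqref{cube2} and H\"older's inequality give
\[
m^2+m-m^{3/2}\leq\sum_j(\lambda_j-1)\leq d^{2/3}(m+4/3).
\]
Hence $d^{2/3}\geq m-\sqrt m-1/3\geq(\sqrt m-1)^2$.
\end{proof}

\section{Varieties over finite fields}\label{fin_section}

In this section, $a\colon X\to A$ is a generating morphism over $\overline{\F}_p$, with $X$ smooth and projective, $\dim X\geq 2$ and $\dim A=q\geq 1$. Fix an ample class $L$ on $X$. By the Hodge index theorem, the form
\[
x\cdot y:=(x\cdot y\cdot L^{\dim X-2})
\]
on $N:=\NS(X)_\R$ has signature $(1,\rho(X)-1)$. We define $\sC$ using the component which contains $L$.

Choose a finite field $\F_Q$ over which $a$, all classes in $\NS(X)$ and all endomorphisms of $A$ are defined. Let $S$ be the set of eigenvalues of Frobenius on $H:=H^1(A)$. After enlarging $\F_Q$, we may assume that the multiplicative group $\Phi$ generated by $S$ is torsion-free. By Tate's theorem \cite{T1}, $H$ is the sum of its eigenspaces and
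\[
H=\bigoplus_{\alpha\in S}H_\alpha,\qquad
\End(A)\otimes\C=\prod_{\alpha\in S}\End H_\alpha,
\]
where we identify an endomorphism with its action on $H$. Set $m_\alpha:=\dim H_\alpha$.

\subsection{Eigenvectors and nef classes}

We first put a null form on each eigenspace.

\begin{lemma}\label{Jlem}
There is an antilinear bijection $J\colon H\to H$ which commutes with $\End(A)$ and such that
\[
[v,w]:=a^*(v\wedge Jw)\in H^2(X)
\]
is a null form on $H_\alpha$, with values in $N_\C$, for every $\alpha\in S$.
\end{lemma}

\begin{proof}
Set $D:=\End(A)\otimes\R$, and let $\theta\in\bigwedge^2H$ be an ample class. Write $\theta=\sum e_i\wedge f_i$ in a basis of $H$, and let $\psi$ be the symplectic form for which this basis is symplectic. We use the following facts from \cite[\S\S20--21]{M}. The Rosati involution $\dagger$ is the adjoint for $\psi$, and it is a positive involution of $D$. The map $x\mapsto(x\otimes1)\theta$ identifies the symmetric elements of $D$ with $\NS(A)_\R$, and the positive semidefinite ones with the nef classes.

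By positivity, $H$ has a Hermitian inner product $(\ ,\ )$ for which the adjoint of $x\in D$ is $x^\dagger$. Define $J$ by $\psi(v,Jw)=(v,w)$. Then $J$ commutes with $D$. In particular $JH_\alpha=H_{\bar\alpha}$, and the linear map $J^2$ is a scalar on each $H_\alpha$.

Let $0\neq v\in H_\alpha$. The plane $\C v+\C Jv$ is nondegenerate for $\psi$, and it is stable under $J$ and under Frobenius. Hence the orthogonal projector $x$ onto it is also the symplectic projector, and $x\in D\otimes\C$. So $x$ is fixed by both the linear and the antilinear extension of $\dagger$. It is therefore a symmetric, positive semidefinite element of $D$. The corresponding class is $v\wedge Jv/(v,v)$. Thus $\eta:=v\wedge Jv$ is a nonzero nef class with $\eta^2=0$.

It remains to see that $a^*\eta\neq 0$. For morphisms $u$, $u'$ from a projective variety to $A$, we have
\[
(u+u')^*\eta+(u-u')^*\eta\equiv 2u^*\eta+2u'^*\eta.
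\]
Since $\eta$ is nef, the morphisms $u$ with $u^*\eta\equiv 0$ form a group. If $a^*\eta=0$, then the sum map $X^k\to A$ pulls $\eta$ back to zero. This map is surjective for large $k$, a contradiction. So $[v,v]\in\sC$, and $[v,w]\in N_\C$ by polarization.
\end{proof}

\subsection{Radicals and pencils}

For $\xi\in N_\C$, let $U_\xi\subset H$ be the radical of the alternating form
\[
\omega_\xi(v,w):=\int_Xa^*(v\wedge w)\,\xi\,L^{\dim X-2}.
\]
This form pairs $H_\alpha$ only with $H_{Q/\alpha}=JH_\alpha$. Hence $U_\xi$ is the sum of its intersections with the $H_\alpha$, and
\[
U_\xi=\bigoplus_\alpha(H_\alpha)_\xi\qquad\text{for }\xi\in\sC.
\]
A real class $\xi\in\sC$ need not come from a pencil. We show that it does when its radical is large.

\begin{proposition}\label{pencilprop}
Assume that $\xi\in\sC$ and $\dim U_\xi>q$.
\begin{enumerate}
\item\label{pen1} We have $U_\xi=H^1(B)$ for a quotient $A\to B$ in which the image of $X$ is a curve. Moreover, $a^*(\bigwedge^2U_\xi)=\C\xi$.
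\item\label{pen2} For $u\in H$, set $Z(u):=\{v\in H\mid a^*(u\wedge v)=0\}$. If $u$, $u'\in U_\xi$ are linearly independent, then $U_\xi=Z(u)+Z(u')$.
\end{enumerate}
\end{proposition}

\begin{proof}
\eqref{pen1}
For $\zeta\in\NS(X)_\Q$, we have $\omega_\zeta(v,w)=\psi(e(\zeta)v,w)$ with $e(\zeta)\in\End(A)\otimes\Q$. Up to sign, $e(\zeta)$ is the endomorphism attached to $\theta$ and the $1$-cycle $a_*(\zeta\cdot L^{\dim X-2})$, see \cite{Ma}. Extend $e$ linearly to $N_\C$. The representation of $\End(A)\otimes\Q$ on $H$ has rational character, so its isomorphism class is invariant under $\Aut(\C)$. Hence $\dim U_{\sigma\xi}=\dim U_\xi>q$ for all $\sigma\in\Aut(\C)$.

It follows that $U_\xi\cap U_{\sigma\xi}$ contains an eigenvector $v\neq 0$. Then $[v,v]$ is a nonzero multiple of $\xi$, and $[v,v]\cdot\sigma\xi=0$. So $\xi\cdot\sigma\xi=0$ for all $\sigma$. The conjugates of $\xi$ therefore span a totally isotropic subspace defined over $\Q$. By the Hodge index theorem this subspace is a line, and we may assume that $\xi$ is rational.

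Now $U_\xi=\ker e(\xi)$ is equal to $H^1(B)$ for a quotient $B$ of $A$. Let $\eta\in N$ be the pullback of an ample class of $B$. It is nonzero and nef, and $\eta\cdot\xi=0$ because it comes from $\bigwedge^2U_\xi$. Thus $\eta\in\R\xi$ and $\eta\cdot\eta=0$. So the image of $X$ in $B$ is a curve, and the pullback of $H^2(B)$ is $\C\eta=\C\xi$.

\eqref{pen2}
For $u$, $w\in U_\xi$, write $a^*(u\wedge w)=\varphi(u,w)\xi$. The radical of $\varphi$ is Frobenius-stable. It contains no eigenvector $v\neq0$, since $Jv\in\ker e(\xi)$ and $[v,v]\neq 0$. So $\varphi$ is nondegenerate.

Let $0\neq u\in U_\xi$ and $v\in Z(u)$, and choose $w\in U_\xi$ with $\varphi(u,w)=1$. Then $\xi\cup a^*v=a^*(u\wedge w\wedge v)=0$, so $v\in U_\xi$. Hence $Z(u)$ is the hyperplane of $U_\xi$ orthogonal to $u$ under $\varphi$. Independent vectors give distinct hyperplanes.
\end{proof}

\subsection{Products of eigenspaces}

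Let $r$ be the rank of $a^*$ on $H^2(A)=\bigwedge^2H$. For $v,w\in H_\alpha$ and $v',w'\in H_\beta$, we have
\[
[v,w]\cdot[v',w']=-\int_Xa^*(v\wedge v')\,a^*(Jw\wedge Jw')\,L^{\dim X-2}.
\]
So the image of $H_\alpha\otimes H_\beta$ in $H^2(X)$ has dimension at least $r(H_\alpha,H_\beta)$. Frobenius acts on this image by $\alpha\beta$. Therefore
\begin{equation}\label{sumeq}
r\geq\sum_{\gamma}\ \max_{\alpha\beta=\gamma}r(H_\alpha,H_\beta),
\end{equation}
where $\gamma$ runs over the products of two elements of $S$.

\begin{proposition}\label{weightprop}
Assume that $\dim U_\xi\leq q$ for all $\xi\in\sC$. Then there are functions $f$, $g\colon S\to\Z_{\geq 0}$ with the following properties.
\begin{enumerate}
\item\label{w1} $m_\alpha\leq 2\max\{f(\alpha),g(\alpha)\}$ for all $\alpha$.
\item\label{w2} $\sum_\alpha f(\alpha)\geq q/3$ and $\sum_\alpha g(\alpha)\geq q/3$.
\item\label{w3} $r(H_\alpha,H_\beta)\geq(f(\alpha)g(\beta))^{3/4}/13$ for all $\alpha$, $\beta$.
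\end{enumerate}
\end{proposition}

\begin{proof}
If $\dim U_\xi\geq q/3$ for some $\xi\in\sC$, set $f(\alpha):=\dim(H_\alpha)_\xi$ and $g(\alpha):=m_\alpha-f(\alpha)$. Then \eqref{w1} and \eqref{w2} are clear, and \eqref{w3} follows from Lemma \ref{easylem}.

Assume now that $\dim U_\xi<q/3$ for all $\xi\in\sC$. If $H_\alpha$ is stable, set $w_\alpha:=m_\alpha$. Otherwise, choose $\xi_\alpha\in\sC$ such that $w_\alpha:=\dim(H_\alpha)_{\xi_\alpha}\geq m_\alpha/2$. Then $\sum w_\alpha\geq q$.

Group the unstable indices according to the ray of $\xi_\alpha$. Each group has total weight less than $q/3$. So we can distribute the groups between two sets $I_1$, $I_2$ whose total weights differ by at most $q/3$. Let $f$ be $0$ on $I_2$ and $w$ elsewhere, and let $g$ be $0$ on $I_1$ and $w$ elsewhere. Then \eqref{w1} and \eqref{w2} hold.

To check \eqref{w3}, let $f(\alpha)g(\beta)\neq 0$. If $H_\alpha$ and $H_\beta$ are both stable, apply Proposition \ref{nullprop} \eqref{null1} in both orders and take the geometric mean. Otherwise we may assume, by symmetry, that $H_\alpha$ is unstable. Then either $H_\beta$ is stable, or $(H_\beta)_{\xi_\alpha}\cap(H_\beta)_{\xi_\beta}=0$. In both cases $m_\beta-\dim(H_\beta)_{\xi_\alpha}\geq w_\beta/2$. Lemma \ref{easylem} gives $r(H_\alpha,H_\beta)\geq w_\alpha w_\beta/2$.
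\end{proof}

\section{Examples}\label{ex_section}

We show that a hypothesis on pencils is necessary, and that Theorem \ref{mainthm} \eqref{main3} is asymptotically sharp.

\begin{example}
The product of curves of genera $g$ and $q-g$ has irregularity $q$ and $b_2=4g(q-g)+2$. For fixed $g$, this is at most linear in $q$.
\end{example}

\begin{example}\label{fanoex}
Let $t$ be a power of $p$, let $Y_t\subset\pr^4$ be the Fermat threefold of degree $t+1$, and let $X_t$ be its scheme of lines. We use the following results of Cheng \cite{C1,C2}. The scheme $X_t$ is a smooth irreducible surface, its Albanese variety is supersingular, the incidence correspondence induces an isomorphism $H^3(Y_t)\simeq H^1(X_t)$, and
\[
b_1(X_t)=t(t-1)(t^2+1),\qquad b_2(X_t)=(t^2+1)(t^4-t^3+1).
\]
In particular, $b_2(X_t)/b_1(X_t)^{3/2}\to 1$ as $t\to\infty$.

We check that, for large $t$, there is no pencil $X_t\to C$ of genus $g>q(X_t)/2$. Two distinct pencils give a surjection onto the product of their bases, so their genera add up to at most $q(X_t)$. Such a pencil would therefore be unique, and the simple group $\mathrm{PSU}_5(t)\subset\Aut Y_t$ would act on $C$. The order of this group grows like $t^{24}$, whereas $|\Aut C|=O(g^4)=O(t^{16})$ by \cite{St}. So the action on $C$ is trivial, and the invariant part of $H^3(Y_t)$ has dimension at least $2g$.

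On the other hand, under the diagonal automorphisms, $H^3(Y_t)$ is a sum of distinct characters $(a_0,\dots,a_4)$ with $0\neq a_i\in\Z/(t+1)$ and $\sum a_i=0$, see \cite{SK}. Such a character is trivial on the diagonal matrices of determinant one only if $a_0=\dots=a_4$. There are at most four of these. So $2g\leq 4$, which is impossible for large $t$.
\end{example}

We can now deduce Corollary \ref{maincor} from Theorem \ref{mainthm}. If the image of $X$ in a quotient $B$ of $\Alb X$ is a curve, then Stein factorization gives a pencil $X\to C$ whose Jacobian surjects onto $B$. So the Albanese morphism of a variety as in \eqref{cor1} is not curve-dominated. This proves \eqref{cor1}, and \eqref{cor2} follows with Example \ref{fanoex}.

For \eqref{cor3}, we may assume $n>0$. Note that $E(\Bbbk(X))/E(\Bbbk)=\Hom(\Alb X,E)$. Hence $n=4q$, where $q$ is the largest integer for which there is a generating morphism $X\to E^q$. By the assumption, this morphism is not curve-dominated. Since $H^2(E^q)$ is spanned by divisor classes, Theorem \ref{mainthm} \eqref{main3} gives $\rho(X)>(\sqrt{n/2}-1)^3$. This is the stated bound. Finally, $\Alb X_t$ is isogenous to a power of $E$ by \cite[Theorem 4.2]{O}. So for large $t$ the surface $X_t$ satisfies the assumption, with $n=2b_1(X_t)$ and $\rho(X_t)\leq b_2(X_t)$. Thus the bound is asymptotically attained.

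\section{Proof of Theorem \ref{mainthm}}

Let $a\colon X\to A$ be as in Theorem \ref{mainthm}. Since $a$ is not curve-dominated, $\dim X\geq 2$.

\subsection{Reduction to a finite field}

Spread out $a$ over a finitely generated normal $\F_p$-domain $R$. We arrange that $X$ becomes smooth and projective with geometrically connected fibers, that $A$ becomes an abelian scheme, and that all endomorphisms of $A$ are defined over $R$. After localizing $R$, the Newton polygon is constant \cite[Theorem 2.3.1]{K}.

Let $a_0\colon X_0\to A_0$ be a geometric fiber over a closed point. Smooth proper base change identifies the ring homomorphisms $a^*$ and $a_0^*$. A morphism is generating if and only if it is injective on $H^1$. So $a_0$ is generating, and it has the same invariants $q$, $r$, $s$ as $a$. We use the notation of Section \ref{fin_section} for $a_0$.

\begin{lemma}\label{speclem}
We have $\dim U_\xi\leq q$ for all $\xi\in\sC$.
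\end{lemma}

\begin{proof}
Assume that $U:=U_\xi$ has dimension greater than $q$, and regard it as a subspace of $H^1(A)$. The absolute Galois group of the fraction field of $R$ acts on the cohomology of $X$ and $A$, preserving cup products and $a^*$. So for any element $\sigma$ of this group, $\sigma U$ also has the property in Proposition \ref{pencilprop} \eqref{pen2}. Since $\dim(U\cap\sigma U)\geq 2$, we get $\sigma U=U$.

Over a finitely generated field of characteristic $p$, the Galois action on $H^1(A,\Q_\ell)$ is semisimple, and its commutant is $\End(A)\otimes\Q_\ell$. This is a theorem of Zarhin and Mori, see \cite{Z}. Hence some $x\in\End(A)\otimes\overline\Q_\ell$ has image $U$ on $H$.

By Proposition \ref{pencilprop} \eqref{pen1}, $U=H^1(A_0/A')$ for an abelian subvariety $A'\subset A_0$. The condition $x^*H\subset U$ says that the specialization of $x$ vanishes on $A'$. This is a linear condition defined over $\Q$. Rational solutions are Zariski dense among all solutions, so we can choose $x\in\End(A)$ with $x^*H=U$.

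The quotient $B:=x(A)$ has dimension greater than $q/2$. An ample class of $B$ lies in $\bigwedge^2U$, so its pullback to $X$ has square zero by Proposition \ref{pencilprop} \eqref{pen1}. Hence the image of $X$ in $B$ is a curve, contrary to our assumption.
\end{proof}

From now on we work with $a_0$, and we fix $f$, $g$ as in Proposition \ref{weightprop}. For a place $v$ of $\overline\Q$ above $p$, define a homomorphism
\[
\lambda_v\colon\Phi\to\Q,\qquad \lambda_v(\alpha):=v(\alpha)/v(Q).
\]
Its values on $S$ are the $s$ slopes of $A$.

The homomorphisms $\lambda_v$ are jointly injective. Indeed, an element of their common kernel is an algebraic unit whose conjugates all have the same absolute value. It is therefore a root of unity, and $\Phi$ is torsion-free.

\subsection{The case $s=1$}

In this case $S$ has one element, so $H$ itself carries a null form. If $H$ is stable, then $r>(\sqrt{2q}-1)^3$ by Proposition \ref{nullprop} \eqref{null2}. Otherwise $\dim U_\xi=q$ for some $\xi\in\sC$ by Lemma \ref{speclem}, and Lemma \ref{easylem} gives $r\geq q^2$. Since $(x-1)^3\leq 27x^4/256<x^4/4$ for $x>0$, we have $q^2>(\sqrt{2q}-1)^3$. This proves Theorem \ref{mainthm} \eqref{main3}.

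\subsection{The case $s\leq 2$}

We use the inequality of Woodall \cite{W} and Hajela--Seymour \cite{HS}: for $0\leq x,y\leq 1$ and $\kappa=\log 3/\log 4$,
\[
(xy)^\kappa+\max\{x(1-y),(1-x)y\}^\kappa+((1-x)(1-y))^\kappa\geq 1.
\]
It remains true for the smaller exponent $3/4$. Hence, for nonnegative functions $f'$, $g'$ on $\{0,1\}^k\subset\Z^k$, we have
\begin{equation}\label{cubeeq}
\sum_z\max_{x+y=z}(f'(x)g'(y))^{3/4}\geq\Bigl(\sum f'\cdot\sum g'\Bigr)^{3/4}.
\end{equation}
To see this, split the sum according to the last coordinate of $z$, apply induction on $k$ to the three parts, and then apply the preceding inequality.

Finitely many $\lambda_v$ embed $\Phi$ in some $\Q^k$. Since $s\leq 2$, they send $S$ into an affine copy of $\{0,1\}^k$. By \eqref{sumeq}, \eqref{cubeeq} and Proposition \ref{weightprop},
\[
r\geq\frac1{13}\Bigl(\frac q3\Bigr)^{3/2}\geq\frac{q^{3/2}}{68}.
\]
This proves Theorem \ref{mainthm} \eqref{main2}.

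\subsection{The general case}

Set $K:=\max\{2,r/q\}$, and let $M$ be the largest value taken by $f$ or $g$. Say $f(\alpha_0)=M$. The products $\alpha_0\beta$ with $\beta\in S$ are distinct, so \eqref{sumeq} gives
\begin{equation}\label{Meq}
r\geq\frac1{13}\sum_\beta(Mg(\beta))^{3/4}\geq\frac{\sqrt M}{13}\sum_\beta g(\beta)\geq\frac{q\sqrt M}{39}.
\end{equation}
Thus $m_\alpha\leq 2M\leq K^{O(1)}$ for all $\alpha$, and $q\leq K^{O(1)}|S|$.

We now write $\Phi$ additively. The group $\Gal(\overline\Q/\Q)$ acts linearly on $\Phi_\Q$ and preserves $S$.

\begin{claim}\label{pfrclaim}
There are a Galois-stable subspace $V\subset\Phi_\Q$ of dimension $d=O(\log K)$ and a coset of $V$ whose intersection $S_0$ with $S$ satisfies $|S_0|\geq K^{-O(1)}|S|$.
\end{claim}

\begin{proof}
Let $S_1$, $S_2$ be the supports of $f$, $g$. We have $S=S_1\cup S_2$ and $|S_i|\geq q/(3M)$. By \eqref{sumeq}, $|S_1+S_2|\leq Kq$. The Pl\"unnecke--Ruzsa inequality \cite[\S6.5]{TV} gives $|S_1+S_1|\leq|S_1+S_2|^2/|S_2|$, and similarly for $S_2+S_2$. Hence $|S+S|\leq K^{O(1)}|S|$.

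We apply \cite[Theorem 1.3]{GGMT}: a finite subset $T$ of a lattice with $|T+T|\leq\kappa|T|$, where $\kappa\geq2$, has a subset of size at least $\kappa^{-O(1)}|T|$ whose affine span has dimension $O(\log\kappa)$. We get $S'\subset S$ with $|S'|\geq K^{-O(1)}|S|$, lying in a coset of a subspace $V'$ of dimension $O(\log K)$. Then $S$ meets at most $|S+S'|/|S'|\leq K^{O(1)}$ cosets of $V'$.

It remains to make the subspace Galois-stable. Let $\mathbf z$ be a uniform random element of $S$. For a subspace $V\subset\Phi_\Q$, set
\[
\eta(V):=\mathbf H(\mathbf z\bmod V)+\dim V,
\]
where $\mathbf H$ denotes Shannon entropy. The function $\eta$ is Galois-invariant, it takes finitely many values, and $\eta(V')=O(\log K)$. The pair $(\mathbf z\bmod V_1,\mathbf z\bmod V_2)$ determines $\mathbf z\bmod(V_1\cap V_2)$, and each entry determines $\mathbf z\bmod(V_1+V_2)$. By the submodularity of entropy,
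\[
\eta(V_1\cap V_2)+\eta(V_1+V_2)\leq\eta(V_1)+\eta(V_2).
\]
So the sum of two minimizers of $\eta$ is a minimizer. The largest minimizer $V$ is thus unique, and hence Galois-stable. Both $\dim V$ and $\mathbf H(\mathbf z\bmod V)$ are $O(\log K)$. Finally, some coset has probability at least $\exp(-\mathbf H(\mathbf z\bmod V))$.
\end{proof}

\begin{claim}\label{slopeclaim}
Each $\lambda_v$ takes at most $K^{O(1)}$ values on $S_0$.
\end{claim}

\begin{proof}
By Tate's formula for the local invariants of $\End(A_0)\otimes\Q$ \cite[Th\'eor\`eme 1]{T2}, we have
\begin{equation}\label{HTeq}
m_\alpha\,[\Q(\alpha)_v:\Q_p]\,\lambda_v(\alpha)\in\Z.
\end{equation}
The local degree $[\Q(\alpha)_v:\Q_p]$ is the size of the orbit of $\alpha$ under the decomposition group $\Gamma_v$. We bound it for $\alpha\in S_0$.

The Galois conjugates of $S_0$ are equal or disjoint. So the stabilizer $\Gamma'$ of $S_0$ in $\Gamma_v$ has index at most $|S|/|S_0|\leq K^{O(1)}$. An element of $\Gamma'$ which is trivial on $V$ acts on the finite set $S_0$ by a translation, hence trivially. Thus $\Gamma'$ acts on $S_0$ through its image $\Gamma''\subset\GL(V)$.

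The group $\Gamma''$ is the Galois group of a finite extension of $p$-adic fields. So it has a normal $p$-subgroup whose quotient is an extension of a cyclic group by a cyclic group. By Minkowski's theorem \cite[\S1]{Se}, a finite $p$-subgroup of $\GL_d(\Q)$ has order at most $p^{dp/(p-1)^2}\leq 4^d$. Also, a finite subgroup of $\GL_d(\Q)$ embeds in $\GL_d(\F_3)$, so its elements have order at most $3^d$. Hence $|\Gamma''|\leq 36^d\leq K^{O(1)}$.

The local degrees are therefore at most $K^{O(1)}$. By \eqref{HTeq}, the numbers $\lambda_v(\alpha)\in[0,1]$ with $\alpha\in S_0$ have denominators at most $K^{O(1)}$.
\end{proof}

Since the $\lambda_v$ are jointly injective, $d$ of them separate the points of any coset of $V$. By Claim \ref{slopeclaim}, $|S_0|\leq\min\{s,K^{O(1)}\}^d$. By Claim \ref{pfrclaim}, $q\leq K^{O(1)}|S_0|$ and $d=O(\log K)$. Therefore
\[
\log q=O\bigl((\log K)^2\bigr)\qquad\text{and}\qquad\log q=O\bigl(\log K\cdot\log(2s)\bigr).
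\]
By \eqref{Meq} we have $r\geq q/39$, and so $r\geq Kq/78$. This gives Theorem \ref{mainthm} \eqref{main1} and finishes the proof.

\begin{remark}\label{openrmk}
We do not know whether $r>(\sqrt{2q}-1)^3$ holds for every Newton polygon. If $v$ and $w$ lie in different eigenspaces, then $v\wedge Jw$ is not a combination of divisor classes, and the Hodge index theorem does not apply to it. This is why we obtain null forms only on the individual spaces $H_\alpha$.
\end{remark}

\end{document}
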